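\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\setenumerate{label=\textup{(\textit{\roman*})}}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PP}{\mathbb{P}}

\title{Canonical dimension of split groups of types $F_4$ and $E_6$}
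\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The canonical dimension of the split groups of types $F_4$ and $E_6$ is known to be at least $8$, by a computation at the prime $3$. We prove that it equals $8$ for the simply connected groups, over every field of characteristic different from $2$ and $3$. The proof constructs an explicit $8$-dimensional generic splitting variety for every Albert algebra. It also gives the canonical dimension of every flag variety of type $F_4$ or strongly inner type $E_6$, and it lowers the known upper bounds for $E_7$ and $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

Canonical dimension, introduced by Berhuy and Reichstein \cite{BR}, counts the parameters needed to split an algebraic object generically. We use the formulation of Karpenko and Merkurjev \cite{KM}. Let $X$ be a smooth geometrically integral variety over a field $F$. A field extension $L/F$ is a \emph{splitting field} of $X$ if $X(L)\neq\emptyset$. A splitting field $E$ is \emph{generic} if it admits an $F$-place to every splitting field of $X$.

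\begin{definition}
The \emph{canonical dimension} $\cd(X)$ is the least transcendence degree over $F$ of a generic splitting field of $X$. For a split semisimple group $G$ over $F$, the \emph{canonical dimension} $\cd(G)$ is the maximum of $\cd(T)$ over all $G$-torsors $T$ over all field extensions of $F$.
\end{definition}

For each prime $p$ there is a variant $\cd_p\le\cd$, which disregards field extensions of degree prime to $p$. It can be read off from Chow rings modulo $p$, and it has been computed for the split simple groups \cite{KM,Zainoulline}. For example, the simply connected groups of types $F_4$ and $E_6$ have $\cd_2=3$ and $\cd_3=8$, and $\cd_p=0$ for $p\ge5$.

Much less is known about $\cd(G)$ itself, and computing it is a basic open problem in the subject \cite{BR,KarpenkoICM}. We solve it for two exceptional groups. Throughout the paper, all fields have characteristic different from $2$ and $3$, and the symbols $F_4$, $E_6$, $E_7$, $E_8$ denote the split simply connected groups.

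\begin{theorem}\label{thm:main}
We have $\cd(F_4)=\cd(E_6)=8$.
\end{theorem}

Most known values of $\cd(G)$ concern groups with at most one torsion prime. These include the special orthogonal groups, $\mathrm{PGL}_n$ for $n$ a prime power, and $G_2$; see \cite{KarpenkoICM}. Karpenko settled the groups $\mathrm{Spin}_n$ for $n\le16$ and for infinitely many larger $n$ \cite{KarpenkoSpin,KarpenkoSmall}. For a group with two torsion primes, Colliot-Th\'el\`ene, Karpenko, and Merkurjev proved that $\cd(\mathrm{PGL}_6)=3$ in characteristic zero \cite{CTKM}. As far as we know, $G_2$ is the only exceptional type whose canonical dimension was previously determined. Using multiplicity-free products of Schubert divisors, Devyatov \cite{Devyatov} proved
\[
\cd(E_6)\le17,\qquad \cd(E_7)\le37,\qquad \cd(E_8)\le86.
\]
Xiong and Zainoulline \cite{XZ} recovered these bounds and obtained bounds for further groups, including $F_4$.

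The difficulty with $F_4$ and $E_6$ is that there are obstructions to splitting at both $2$ and $3$. For $\mathrm{PGL}_6$, the contributions of the two primes add up: $3=1+2$. The same behavior here would give $3+8=11$. Theorem~\ref{thm:main} shows that the obstruction at $2$ can instead be removed at no extra cost. It follows from the next result about Albert algebras, the objects classified by $F_4$-torsors.

\begin{theorem}\label{thm:variety}
For every Albert algebra $J$ over $F$, there is an $8$-dimensional $F$-variety $Y$, a torsor under a simply connected group of type $A_2$, such that for every field extension $L/F$,
\[
Y(L)\neq\emptyset\quad\Longleftrightarrow\quad J_L\text{ is split}.
\]
\end{theorem}

When $J$ is a first Tits construction, there is no obstruction at $2$, and $Y$ is the Merkurjev--Suslin variety $\{\Nrd(a)=\lambda\}$ of a degree $3$ algebra \cite{MS}. This case is classical. The content of Theorem~\ref{thm:variety} is that dimension $8$ still suffices when both obstructions are present.

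The construction also determines the canonical dimension of each individual flag variety. Let $\Iso(J)$ be the group of linear maps preserving the cubic norm of $J$, and let $\pi_5(J)$ be the $5$-fold Pfister form of $J$. For a nonempty set $\Theta$ of nodes of the Dynkin diagram, in Bourbaki's numbering, let $X_\Theta$ be the corresponding flag variety. Our convention is that single nodes correspond to maximal parabolic subgroups.

\begin{corollary}\label{cor:flags}
The canonical dimension of $X_\Theta$ is given by the following table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|c|c|c}
\text{group}&\text{type}&J\text{ division}&J\text{ reduced, not split}&J\text{ split}\\ \hline
\Aut(J)&\Theta\neq\{4\}&8&3&0\\
\Aut(J)&\Theta=\{4\},\ \pi_5(J)\text{ hyperbolic}&8&0&0\\
\Aut(J)&\Theta=\{4\},\ \pi_5(J)\text{ anisotropic}&15&15&\text{--}\\
\Iso(J)&\Theta\not\subseteq\{1,6\}&8&3&0\\
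\Iso(J)&\Theta\subseteq\{1,6\}&8&0&0
\end{array}
\]
\end{corollary}

For the two remaining exceptional types we do not find the exact value, but we improve the upper bounds. The lower bounds below are the known values of $\cd_2$ \cite{Zainoulline}.

\begin{corollary}\label{cor:E7E8}
We have $17\le\cd(E_7)\le29$ and $60\le\cd(E_8)\le79$.
\end{corollary}

Section~\ref{sec:prelim} states the published results that we use. Section~\ref{sec:variety} constructs the variety $Y$ and proves Theorems~\ref{thm:main} and~\ref{thm:variety}. Section~\ref{sec:flags} deduces the two corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Canonical dimension}
By definition, $\cd(X)$ depends only on the class of splitting fields of $X$, and it is $0$ if $X(F)\neq\emptyset$. For a torsor $T$ under a split semisimple group, we write $\Fl(T)$ for the quotient of $T$ by a Borel subgroup.

\begin{proposition}[\cite{KM}]\label{prop:cd}
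Let $X$ be a smooth geometrically integral $F$-variety.
\begin{enumerate}
\item The function field $F(X)$ is a generic splitting field of $X$. In particular, $\cd(X)\le\dim X$.
\item If $X$ is projective, then $\cd(X_{F'})\le\cd(X)$ for every field extension $F'/F$.
\item A torsor $T$ under a split semisimple group has the same splitting fields as $\Fl(T)$.
\end{enumerate}
\end{proposition}

\begin{example}\label{ex:pfister}
The projective quadric of an anisotropic $n$-fold Pfister form, where $n\ge2$, has canonical dimension $2^{n-1}-1$ \cite{KMquadrics}.
\end{example}

\subsection{Unitary involutions in degree $3$}
Our reference for involutions is \cite{KMRT}. Let $K$ be a quadratic \'etale $F$-algebra with nontrivial automorphism $z\mapsto\bar z$, and put $N(z)=z\bar z$. Let $B$ be an Azumaya algebra of degree $3$ over $K$, so that $\dim_FB=18$. We allow $K=F\times F$, so these notions are stable under field extensions.

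\begin{definition}
A \emph{unitary involution} on $B$ is an anti-automorphism $\sigma$ of order $2$ that restricts to $z\mapsto\bar z$ on $K$. We write $\Sym(\sigma)$ for its space of fixed elements, and $\Sym(\sigma)^\times$ for the set of invertible ones. An element $g\in B$ is \emph{unitary} if $g\sigma(g)=1$.
\end{definition}

The $F$-space $\Sym(\sigma)$ has dimension $9$. The reduced norm satisfies $\Nrd(\sigma(b))=\overline{\Nrd(b)}$, so it maps $\Sym(\sigma)$ into $F$. The unitary elements of reduced norm $1$ form a simply connected $F$-group $\SU(B,\sigma)$ of type $A_2$, which has dimension $8$.

For $c\in B^\times$, let $\Int(c)$ be the map $x\mapsto cxc^{-1}$. The unitary involutions on $B$ are exactly the maps $\Int(w)\circ\sigma$ with $w\in\Sym(\sigma)^\times$ \cite[\S2]{KMRT}. Two of them are \emph{conjugate} if they are conjugate by some $\Int(c)$. A direct computation gives
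\begin{equation}\label{eq:conj}
\Int(c)\circ\sigma\circ\Int(c)^{-1}=\Int(c\sigma(c))\circ\sigma .
\end{equation}

The trace form on $\Sym(\sigma)$ determines a $3$-fold Pfister form $\pi(\sigma)$ over $F$, compatibly with field extensions. Haile, Knus, Rost, and Tignol showed that this form classifies $\sigma$.

\begin{proposition}[{\cite{HKRT}, \cite[\S19]{KMRT}}]\label{prop:HKRT}
Suppose that $B$ admits a unitary involution.
\begin{enumerate}
\item Two unitary involutions $\sigma$ and $\sigma'$ on $B$ are conjugate if and only if $\pi(\sigma)\cong\pi(\sigma')$.
\item There is a unitary involution $\sigma$ on $B$ such that $\pi(\sigma)$ is hyperbolic.
\end{enumerate}
\end{proposition}

An involution as in (\textit{ii}) is called \emph{distinguished}. If $K=F\times F$, then all unitary involutions on $B$ are conjugate and distinguished.

\subsection{Albert algebras}
An \emph{Albert algebra} is an exceptional central simple Jordan algebra of dimension $27$. It is called \emph{reduced} if it is not a division algebra. Every Albert algebra $J$ has a $3$-fold Pfister form $\pi_3(J)$ and a $5$-fold Pfister form $\pi_5(J)$, due to Serre and Rost. Both are compatible with field extensions.

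\begin{proposition}[{\cite[\S\S37--40]{KMRT}, \cite{Petersson}}]\label{prop:albert}
Let $J$ be an Albert algebra over $F$.
\begin{enumerate}
\item The algebra $J$ is split if and only if it is reduced and $\pi_3(J)$ is hyperbolic.
\item If $J$ is a division algebra, then it remains one over every finite extension of degree prime to $3$, and it becomes reduced over some cubic extension.
\end{enumerate}
Moreover, an Albert division algebra exists over some field extension of $F$.
\end{proposition}

Let $\tau$ be a unitary involution on $B$, and let $u\in\Sym(\tau)^\times$ and $\mu\in K^\times$ satisfy $\Nrd(u)=N(\mu)$. The \emph{Tits construction} makes $\Sym(\tau)\oplus B$ into an Albert algebra $J(B,\tau,u,\mu)$, and it commutes with field extensions. The case $K=F\times F$ is called the \emph{first} Tits construction.

\begin{proposition}[{\cite[\S\S39--40]{KMRT}, \cite{PR}}]\label{prop:tits}
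Every Albert algebra $J$ over $F$ is isomorphic to some $J(B,\tau,u,\mu)$. For any such presentation:
\begin{enumerate}
\item $J$ is reduced if and only if $\mu\in\Nrd(B^\times)$;
\item $\pi_3(J)\cong\pi(\Int(u)\circ\tau)$.
\end{enumerate}
\end{proposition}

\subsection{Flag varieties of types $F_4$ and $E_6$}
The twist of $F_4$ by an $F_4$-torsor is $\Aut(J)$ for an Albert algebra $J$. The twist of $E_6$ by an $E_6$-torsor is called \emph{strongly inner}. It has the form $\Iso(J)$, because the map $H^1(F,F_4\times\mu_3)\to H^1(F,E_6)$ is surjective and the factor $\mu_3$ is central \cite{Garibaldi}. In both cases, $\Fl(T)$ is the variety $X_\Theta$ of the twisted group in which $\Theta$ consists of all nodes.

The Tits indices of these groups give the following.

\begin{proposition}[\cite{Tits,Petersson}]\label{prop:index}
Let $X_\Theta$ be a flag variety of $\Aut(J)$ or $\Iso(J)$, and let $L/F$ be a field extension.
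\begin{enumerate}
\item For $\Aut(J)$ and $\Theta=\{4\}$, we have $X_\Theta(L)\neq\emptyset$ if and only if $J_L$ is reduced and $\pi_5(J)_L$ is hyperbolic.
\item For $\Iso(J)$ and $\Theta\subseteq\{1,6\}$, we have $X_\Theta(L)\neq\emptyset$ if and only if $J_L$ is reduced.
\item In all other cases, $X_\Theta(L)\neq\emptyset$ if and only if $J_L$ is split.
\end{enumerate}
\end{proposition}

The last ingredient is the lower bound, which is a case of the formula of Petrov, Semenov, and Zainoulline for $\cd_p$ in terms of the $J$-invariant.

\begin{proposition}[{\cite[\S\S4 and 6]{PSZ}}]\label{prop:lower}
Let $T$ be an $F_4$-torsor with no splitting field of finite degree prime to $3$. Then $\cd_3(\Fl(T))=8$, and hence $\cd(T)\ge8$.
\end{proposition}

By Proposition~\ref{prop:albert}(\textit{ii}), this applies to the torsor of every Albert division algebra.

\section{Generic splitting varieties of Albert algebras}\label{sec:variety}

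This section proves Theorems~\ref{thm:main} and~\ref{thm:variety}. A torsor under $\SU(B,\sigma)$ tests two things at once: whether a given scalar is a reduced norm, and whether a given involution is conjugate to $\sigma$. The main observation is that $\sigma$ need not be the involution $\tau$ in the Tits construction. It can be any unitary involution on $B$, and when it is distinguished, the two tests together detect the splitting of $J$.

\subsection{Hermitian norm equations}
Fix $B$ and a unitary involution $\sigma$. We begin with the usual description of the torsors under $\SU(B,\sigma)$; compare \cite[\S29]{KMRT}.

\begin{definition}
A pair $(v,\nu)\in\Sym(\sigma)^\times\times K^\times$ is \emph{admissible} for $\sigma$ if $\Nrd(v)=N(\nu)$. For such a pair, $Y(\sigma,v,\nu)$ is the closed subscheme of the affine $F$-space $B$ defined by
\[
b\,\sigma(b)=v,\qquad \Nrd(b)=\nu .
\]
\end{definition}

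We will show that the two equations have a common solution as soon as each has a solution. Arguments of this kind are familiar from the Galois cohomology of special unitary groups \cite{BP}, but we include the details. The first lemma follows from Merkurjev's description of the reduced norms of unitary elements \cite{Merkurjev}, and its proof uses the standard dimension count.

\begin{lemma}\label{lem:unitary}
Let $z\in\Nrd(B^\times)$ satisfy $N(z)=1$. Then $z=\Nrd(g)$ for some unitary $g\in B$.
\end{lemma}

\begin{proof}
Since $B$ has prime degree, there are three cases.

First suppose that $K=F\times F$. Then $B=A\times A^{\mathrm{op}}$ for a central simple $F$-algebra $A$, and we may assume that $\sigma$ exchanges the factors. Write $z=(z_1,z_1^{-1})$ and $z_1=\Nrd(a)$ with $a\in A^\times$. Then $g=(a,a^{-1})$ works.

Next suppose that $K$ is a field and $B=M_3(K)$. Then $\sigma$ is adjoint to a hermitian form. In an orthogonal basis for this form, $g=\diag(z,1,1)$ works.

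Finally, suppose that $B$ is a division algebra, and write $z=\Nrd(b)$. Choose $\iota\in K^\times$ with $\bar\iota=-\iota$. The $F$-subspaces $b\cdot\Sym(\sigma)$ and $\Sym(\sigma)\oplus F\iota$ have dimensions $9$ and $10$, while $\dim_FB=18$. They therefore share a nonzero element
\[
x=bs=s'+t\iota,\qquad s,s'\in\Sym(\sigma),\quad t\in F .
\]
The element $\sigma(x)=s'-t\iota$ commutes with $x$, so $h=x\sigma(x)^{-1}$ is unitary. Since $\Nrd(s)\in F^\times$ and $\bar z=z^{-1}$, we have
\[
\Nrd(h)=\frac{z\Nrd(s)}{\bar z\Nrd(s)}=z^2 .
\]
The central element $z$ is also unitary, and its reduced norm is $z^3$. Hence $g=zh^{-1}$ is unitary and has reduced norm $z$.
\end{proof}

\begin{proposition}\label{prop:points}
Let $(v,\nu)$ be admissible for $\sigma$, and let $L/F$ be a field extension. Then $Y(\sigma,v,\nu)$ has an $L$-point if and only if both of the following hold:
\begin{enumerate}
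\item $\nu\in\Nrd(B_L^\times)$;
\item the involutions $\Int(v)\circ\sigma$ and $\sigma$ are conjugate on $B_L$.
\end{enumerate}
\end{proposition}

\begin{proof}
After extending scalars, we may assume that $L=F$. If $b$ is a rational point, then (\textit{i}) is clear and (\textit{ii}) follows from \eqref{eq:conj}.

Conversely, assume (\textit{i}) and (\textit{ii}). By \eqref{eq:conj}, there is $c\in B^\times$ with $\Int(v)=\Int(c\sigma(c))$. Thus $v=\lambda\,c\sigma(c)$ for some $\lambda\in K^\times$. Both $v$ and $c\sigma(c)$ are fixed by $\sigma$, so $\lambda\in F^\times$. Taking reduced norms and using admissibility gives
\[
N(\nu)=\lambda^3N(\Nrd(c)).
\]
It follows that $\lambda=N(k)$ for $k=\nu/(\lambda\Nrd(c))\in K^\times$. Replacing $c$ by $kc$, we may assume that $v=c\sigma(c)$.

Now put $z=\nu/\Nrd(c)$. Then $N(z)=N(\nu)/\Nrd(v)=1$, and $z$ is a reduced norm by (\textit{i}). Lemma~\ref{lem:unitary} gives a unitary element $g$ with $\Nrd(g)=z$. The element $b=cg$ satisfies $b\sigma(b)=v$ and $\Nrd(b)=\nu$.
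\end{proof}

\begin{lemma}\label{lem:torsor}
If $(v,\nu)$ is admissible for $\sigma$, then $Y=Y(\sigma,v,\nu)$ is a torsor under $\SU(B,\sigma)$. In particular, $Y$ is smooth, geometrically integral, and of dimension $8$.
\end{lemma}

\begin{proof}
The group $\SU(B,\sigma)$ acts on $Y$ by right multiplication. Let $R$ be a commutative $F$-algebra, and let $b,b'\in Y(R)$. Both are invertible, since their reduced norm is a unit. The element $g=b^{-1}b'$ has reduced norm $1$, and
\[
g\sigma(g)=b^{-1}v\,\sigma(b)^{-1}=1 .
\]
So the action on $Y(R)$ is simply transitive whenever $Y(R)$ is nonempty. Over a separable closure of $F$, both $K$ and $B$ split, so $Y$ has a point there by Proposition~\ref{prop:points}.
\end{proof}

\subsection{Changing the involution}
Fix an Albert algebra $J=J(B,\tau,u,\mu)$, and put $\rho=\Int(u)\circ\tau$. The pair $(u,\mu)$ is admissible for $\tau$. The next lemma moves it to any other involution, keeping both $\rho$ and the class of $\mu$ modulo reduced norms.

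\begin{lemma}\label{lem:change}
For every unitary involution $\sigma$ on $B$, there is a pair $(v,\nu)$, admissible for $\sigma$, such that
\[
\Int(v)\circ\sigma=\rho\qquad\text{and}\qquad \nu\mu^{-1}\in\Nrd(B^\times).
\]
\end{lemma}

\begin{proof}
Choose $w\in\Sym(\sigma)^\times$ with $\rho=\Int(w)\circ\sigma$, and put $e=\Nrd(uw^{-1})$. The elements $u$ and $w$ are fixed by the unitary involutions $\tau$ and $\sigma$, respectively, so $e\in F^\times$. Define
\[
v=ew,\qquad \nu=e\mu .
\]
Then $v\in\Sym(\sigma)^\times$ and $\Int(v)\circ\sigma=\rho$, and $\nu\mu^{-1}=e$ is a reduced norm. The pair is admissible because
\[
\Nrd(v)=e^3\Nrd(w)=e^2\Nrd(u)=e^2N(\mu)=N(\nu).\qedhere
\]
\end{proof}

For each $\sigma$, we fix such a pair and write $Y_\sigma=Y(\sigma,v,\nu)$.

\begin{theorem}\label{thm:general}
Let $\sigma$ be a unitary involution on $B$, and let $L/F$ be a field extension. Then $Y_\sigma(L)\neq\emptyset$ if and only if $J_L$ is reduced and $\pi_3(J)_L\cong\pi(\sigma)_L$.
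\end{theorem}

\begin{proof}
We translate the two conditions in Proposition~\ref{prop:points}, using Lemma~\ref{lem:change}.

Condition (\textit{i}) holds if and only if $\mu\in\Nrd(B_L^\times)$. By Proposition~\ref{prop:tits}(\textit{i}), this means that $J_L$ is reduced.

Condition (\textit{ii}) says that $\rho$ and $\sigma$ are conjugate on $B_L$. By Proposition~\ref{prop:HKRT}(\textit{i}), this means that $\pi(\rho)_L\cong\pi(\sigma)_L$. Finally, $\pi(\rho)\cong\pi_3(J)$ by Proposition~\ref{prop:tits}(\textit{ii}).
\end{proof}

One useful choice is $\sigma=\rho$, for which the condition on Pfister forms always holds.

\begin{corollary}\label{cor:reduce}
The $8$-dimensional variety $Y_\rho$ has an $L$-point if and only if $J_L$ is reduced.
\end{corollary}

The other useful choice is a distinguished involution.

\begin{proof}[Proof of Theorem~\ref{thm:variety}]
Write $J=J(B,\tau,u,\mu)$ by Proposition~\ref{prop:tits}. By Proposition~\ref{prop:HKRT}(\textit{ii}), there is a distinguished involution $\sigma$ on $B$, defined over $F$. Let $Y=Y_\sigma$, which is an $8$-dimensional torsor under $\SU(B,\sigma)$ by Lemma~\ref{lem:torsor}. By Theorem~\ref{thm:general}, $Y$ has an $L$-point if and only if $J_L$ is reduced and $\pi_3(J)_L$ is hyperbolic. By Proposition~\ref{prop:albert}(\textit{i}), this holds if and only if $J_L$ is split.
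\end{proof}

\begin{example}
Let $F=\mathbb{R}$ and $B=M_3(\mathbb{C})$, and let $\tau(b)=b^*$ be the conjugate transpose. Then $J=J(B,\tau,1,1)$ is the compact real Albert algebra, and $\rho=\tau$. The torsor $Y(\tau,1,1)$ given directly by the Tits construction has the real point $b=1$, although $J$ is not split.

Now let $d=\diag(1,-1,-1)$. The involution $\sigma=\Int(d)\circ\tau$ is isotropic, hence distinguished. In the proof of Lemma~\ref{lem:change} we may take $w=d$, which gives $e=1$ and
\[
Y_\sigma=\{b\in M_3(\mathbb{C}) : b\,d\,b^*=1,\ \det b=1\}.
\]
This variety has no real points, because $d$ is indefinite.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be $F_4$ or $E_6$, and let $T$ be a $G$-torsor over an extension $F'$ of $F$. The twisted group is $\Aut(J)$ or $\Iso(J)$ for an Albert algebra $J$ over $F'$. By Propositions~\ref{prop:cd}(\textit{iii}) and~\ref{prop:index}(\textit{iii}), the splitting fields of $T$ are the fields that split $J$. These are the splitting fields of the variety $Y$ in Theorem~\ref{thm:variety}. Proposition~\ref{prop:cd}(\textit{i}) now gives
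\[
\cd(T)=\cd(Y)\le\dim Y=8 .
\]

For the reverse inequality, take an Albert division algebra over some extension of $F$. Its $F_4$-torsor has canonical dimension at least $8$ by Proposition~\ref{prop:lower}. The induced $E_6$-torsor has the same splitting fields, so it has the same canonical dimension.
\end{proof}

\section{Canonical dimension of flag varieties}\label{sec:flags}

\subsection{Types $F_4$ and $E_6$}
We combine Theorem~\ref{thm:variety} and Corollary~\ref{cor:reduce} with the list of splitting fields in Proposition~\ref{prop:index}.

\begin{proof}[Proof of Corollary~\ref{cor:flags}]
Write $X=X_\Theta$. We begin with the third row, where $\dim X=15$. By Proposition~\ref{prop:albert}(\textit{ii}), the algebra $J$ is reduced over an extension $F'$ of degree $1$ or $3$. The form $\pi_5(J)$ stays anisotropic over $F'$ by Springer's theorem, and $X_{F'}$ has the same splitting fields as its quadric. By Proposition~\ref{prop:cd} and Example~\ref{ex:pfister},
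\[
15\ge\cd(X)\ge\cd(X_{F'})=15 .
\]

Now consider the other four rows, and suppose first that $J$ is reduced. In the second and fifth rows, $X$ has a rational point, so $\cd(X)=0$. In the first and fourth rows, $X$ has the same splitting fields as the quadric of $\pi_3(J)$. So $\cd(X)$ is $0$ if $J$ is split and $3$ otherwise.

Suppose finally that $J=J(B,\tau,u,\mu)$ is a division algebra. We have $\cd(X)\le8$ by Theorem~\ref{thm:variety} in the first and fourth rows, and by Corollary~\ref{cor:reduce} in the second and fifth rows. For the lower bound, let $F'=K$ if $K$ is a field, and let $F'=F$ otherwise. Then $J_{F'}$ is still a division algebra. Since $K\otimes_FF'$ is split, $\pi_3(J)_{F'}$ is hyperbolic. Thus, over any extension of $F'$, the algebra $J$ is reduced if and only if it is split. It follows that $X_{F'}$ has the same splitting fields as the $F_4$-torsor of $J_{F'}$. Proposition~\ref{prop:lower} gives $\cd(X)\ge\cd(X_{F'})\ge8$.
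\end{proof}

\subsection{Types $E_7$ and $E_8$}
We pass to larger groups by taking linear sections of flag varieties. This device is due to Karpenko for spinor groups \cite{KarpenkoSpin}, and Devyatov's method \cite{Devyatov} generalizes it. We need a version that accepts an arbitrary bound for a Levi subgroup as input.

\begin{proposition}\label{prop:levi}
Let $G$ be a split simply connected simple group, and let $P$ be the maximal parabolic subgroup of a node $i$. Let $M$ be the derived group of a Levi subgroup of $P$. If $i$ is an end node of a subdiagram of type $A_k$, then
\[
\cd(G)\le\dim(G/P)-k+\cd(M).
\]
\end{proposition}

\begin{proof}
Let $T$ be a $G$-torsor over a field, which we again call $F$. If $F$ is finite, then $T$ is trivial by Lang's theorem, so we assume that $F$ is infinite.

Embed $G/P$ as the orbit of the highest weight line in $\PP(V)$, where $V$ is the Weyl module of the $i$th fundamental weight. The orbit of this line under the subgroup $\mathrm{SL}_{k+1}$ of the given subdiagram is a linear subspace $\PP^k\subseteq G/P$. Twisting $V$ by $T$ gives an $F$-vector space $V_T$ and an embedding of $X=T/P$ in $\PP(V_T)$. Since $F$ is infinite, there is a linear subspace $\Lambda\subseteq\PP(V_T)$ of codimension $k$ with
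\[
\dim(X\cap\Lambda)=\dim(G/P)-k .
\]

Let $E=F(\Fl(T))$, which is a generic splitting field of $T$. Over $E$, the variety $X$ contains a linear subspace $\PP^k$. This subspace meets $\Lambda_E$ in a nonempty linear subspace, so $X\cap\Lambda$ has an $E$-point. Let $x\in X\cap\Lambda$ be the underlying scheme-theoretic point. Its residue field $F(x)\subseteq E$ has transcendence degree at most $\dim(G/P)-k$ over $F$.

Let $Z$ be the fiber of $\Fl(T)\to X$ over $x$, regarded as an $F(x)$-variety. The point $x$ reduces the structure group of $T_{F(x)}$ to $P$, and hence to a Levi subgroup. The quotient of this Levi subgroup by $M$ is $\mathbb{G}_m$, so by Hilbert's Theorem~90 the structure group reduces further to $M$. Therefore $Z=\Fl(T')$ for an $M$-torsor $T'$ over $F(x)$. Choose a generic splitting field $E'/F(x)$ of $Z$ of transcendence degree at most $\cd(M)$.

The field $E'$ splits $T$, because $Z$ maps to $\Fl(T)$. We claim that it is generic. The torsor $T_E$ is trivial, and $G(E)$ acts transitively on $(G/P)(E)$, so $Z(E)\neq\emptyset$. Hence there is an $F(x)$-place from $E'$ to $E$. There is also an $F$-place from $E$ to every splitting field of $T$, and composing the two places proves the claim. The transcendence degree of $E'$ over $F$ is at most $\dim(G/P)-k+\cd(M)$, as required.
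\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E7E8}]
For $G=E_7$, take $i=7$. Then $\dim(G/P)=27$ and $M=E_6$, and the nodes $7,6,5,4,3,1$ form a subdiagram of type $A_6$. Proposition~\ref{prop:levi} and Theorem~\ref{thm:main} give
\[
\cd(E_7)\le27-6+8=29 .
\]
For $G=E_8$, take $i=8$. Then $\dim(G/P)=57$ and $M=E_7$, and the nodes $8,7,6,5,4,3,1$ form a subdiagram of type $A_7$. Thus $\cd(E_8)\le57-7+29=79$.
\end{proof}

\section{Future Directions}

The equality $\cd(G)=\max_p\cd_p(G)$ is now known for $G_2$, $F_4$, and $E_6$, whereas it fails for the adjoint group $\mathrm{PGL}_6$.

\begin{question}
Does this equality hold for $E_7$ and $E_8$? That is, do we have $\cd(E_7)=17$ and $\cd(E_8)=60$?
\end{question}

Albert algebras and the Tits construction exist over every field \cite{Petersson}, which suggests removing our assumption on the characteristic.

\begin{question}
Do Theorems~\ref{thm:main} and~\ref{thm:variety} hold in characteristics $2$ and $3$?
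\end{question}

\end{document}
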